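\documentclass[reqno,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[width=16cm,height=22cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Eh}{\mathcal E}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\dd}{\mathrm d}
\newcommand{\bs}{\boldsymbol}
\newcommand{\tr}[1]{\langle\bs{#1}\rangle}
\newcommand{\inst}{S_{\mathrm{inst}}}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\spec}{spec}
\renewcommand{\Re}{\operatorname{Re}}
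\renewcommand{\Im}{\operatorname{Im}}

\title{Borel summation of asymptotic eigenfunctions\\
for Schr\"odinger operators on a vector bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $H_\hbar=\hbar^2L+\hbar W+V\cdot\mathrm{id}_\Eh$ have real-analytic
coefficients and a non-degenerate potential well, on a vector bundle over a
manifold of any dimension. We prove that the Borel transforms of the WKB series
for the low lying eigenvalues and eigenfunctions continue analytically along
the positive axis, up to a threshold given by the actions of real classical
trajectories. Their truncated Laplace transforms approximate the true
eigenvalues and eigenfunctions with the corresponding exponential error. If
there is no instanton and the Agmon metric is complete, an averaged Borel sum
recovers the eigenvalues and eigenfunctions exactly. Degenerate levels and
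caustics are allowed.
\end{abstract}

\section{Introduction}

This paper concerns the low lying spectrum of a Schr\"odinger operator
\[
 H_\hbar=\hbar^2L+\hbar W+V\cdot\mathrm{id}_\Eh
\]
on a Hermitian vector bundle $\Eh$ over a Riemannian manifold $M$. Here $L$ is
of Laplace type, $W$ is an endomorphism field, and $V$ has a non-degenerate
minimum at a point $p$. The Witten Laplacian on forms is a standard example.

To every level of the harmonic approximation at $p$, degenerate or not,
Ludewig and Rosenberger \cite{LR} attached formal eigenvalues and formal
eigenfunctions of WKB type, extending the scalar constructions of \cite{HS,KS}.
Klein and Rosenberger \cite{KR} compared these series with true Dirichlet
eigenfunctions and applied them to tunneling. The series usually diverge, and
for smooth coefficients they determine the eigenvalues only up to
$O(\hbar^\infty)$. We ask how much they determine when the coefficients are
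real-analytic.

Two kinds of answers are known. The first is local. For analytic scalar
operators, Helffer and Sj\"ostrand \cite{HS} showed that the WKB series are
analytic symbols; see \cite{MS,De} for pseudodifferential and Toeplitz
operators. This amounts to convergence of the Borel transforms near the origin,
and it gives errors $O(e^{-c/\hbar})$ with a small unspecified $c>0$. The second
is Borel summability for special potentials. It was proved for anharmonic
oscillators in \cite{GGS} and extended to degenerate levels in \cite{HP}. These
proofs continue the operator to a large sector of complex couplings. In
dimension one, exact WKB analysis gives much more \cite{DDP,Ni}, by methods
specific to ordinary differential equations. In general, path integral
arguments predict that real instantons are the only obstruction to Borel
summation \cite{BLZ,SSV}. A related picture for heat kernels is studied in
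\cite{LLT}. We know of no earlier theorem establishing this prediction for
general analytic potentials in dimension greater than one.

Our main result, Theorem \ref{main}, replaces the constant $c$ by
\[
 S_0=\min\{\text{least action of an instanton},\ 2\cdot
 \text{Agmon distance from $p$ to the boundary}\}.
\]
The Borel transforms have no singularity on $[0,S_0)$, and the series determine
the eigenvalues up to $O(e^{-s/\hbar})$ for every $s<S_0$. If $S_0=\infty$, they
determine them exactly, by an explicit summation formula. Nothing is assumed
about the size of the complex domain of the coefficients. Neither entry in
$S_0$ can be increased in general (Remark \ref{sharp}).

The proof rests on one observation. When $\lambda=1/\hbar$ is close to the
imaginary axis, the small analytic error $e^{-c|\lambda|}$ is less than
$e^{-s\Re\lambda}$, however large $s$ is. For such $\lambda$ we extend the WKB
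solution through all caustics by Gaussian wave packets, which decay at the rate
given by the classical action. A contour integral and the
Phragm\'en--Lindel\"of principle carry the resulting estimate to the Borel plane
and to real $\hbar$. The tools are classical: analytic symbols \cite{Sj},
Gaussian beams \cite{Ra}, Agmon estimates, and formal spectral projections as in
\cite{HS,KS,LR}. The last step is a version of Rellich's theorem, in the spirit
of \cite{HP}.

\section{Outline of the Results}

Let $(M,g)$ be a connected Riemannian manifold of dimension $n$ and
$(\Eh,\gamma)$ a Hermitian vector bundle. The $L^2$ product $(\cdot,\cdot)$ is
antilinear in its first argument. A symmetric operator of Laplace type can be
written $L=\nabla^*\nabla+K$, with a metric connection $\nabla$ and a symmetric
endomorphism field $K$.

\begin{setup}\label{setup}
The data $M,g,\Eh,\gamma,\nabla,K,W,V$ are real-analytic, $W$ is symmetric and
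$V$ is real. The potential has a non-degenerate minimum at $p$ with $V(p)=0$,
and it has a positive lower bound outside each neighborhood of $p$. Moreover
$|K|+|W|\le C(1+V)$. For small $\hbar>0$, $H_\hbar$ denotes the Friedrichs
extension of $\hbar^2L+\hbar W+V$ from $\Gamma_c^\infty(M,\Eh)$.
\end{setup}

We do not assume that $M$ is complete, so Dirichlet problems are included.
Choose analytic coordinates at $p$ with $g_{ij}(p)=\delta_{ij}$ and
$V=\sum\omega_j^2x_j^2+O(|x|^3)$, $\omega_j>0$. The \emph{levels} of the local
harmonic oscillator are the numbers
\begin{equation}\label{levels}
 \sum\nolimits_j(2\alpha_j+1)\omega_j+e,\qquad \alpha\in\N_0^n,\quad e\in\spec W(p).
\end{equation}

\begin{definition}[Admissible pair]
Let $U$ be an open neighborhood of $p$ and $\phi\ge0$ an analytic solution of
$|\dd\phi|^2=V$ on $U$ with $\phi(p)=0$. The pair $(U,\phi)$ is
\emph{admissible} if, for every $x\in U$, the flow line $\Phi_t(x)$ of
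$2\grad\phi$ stays in $U$ for $t\le0$ and tends to $p$ as $t\to-\infty$.
\end{definition}

Such pairs exist by the analytic unstable manifold theorem, see \cite{HS}. Let
$d(x,y)$ be the distance of the Agmon metric $Vg$ and $d(x)=d(p,x)$. Then
$d\le\phi$ on $U$.

\begin{definition}[Thresholds]\label{thresholds}
An \emph{outgoing trajectory} is a non-constant maximal integral curve
$(x(t),\xi(t))$ of the Hamiltonian $|\xi|^2-V(x)$ which tends to $(p,0)$ as
$t\to-\infty$. Its \emph{action} up to time $t$ is its Agmon length
$J(t)=\int_{-\infty}^t2V(x(t'))\,\dd t'$. It is an \emph{instanton} if it also
tends to $(p,0)$ as $t\to+\infty$. With $\inf\emptyset=\infty$, put
\begin{align*}
 \inst&=\inf\{J(\infty)\colon\text{instantons}\},\qquad
 r_*=\sup\{r\colon\{d\le r\}\text{ is compact}\},\\
 S_2(x)&=\inf\{J(t)\colon\text{outgoing trajectories with }x(t)=x,\
 \xi(t)\ne\dd\phi(x)\},\qquad x\in U,
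\end{align*}
and
\[
 S_0=\min\{\inst,\,2r_*\},\qquad
 S(x)=\min\{\inst+d(x),\ 2r_*-d(x),\ S_2(x)\}-\phi(x).
\]
\end{definition}

Note that $S(x)\le S_0=S(p)$ and $S_0>0$.

\begin{definition}[Borel sums]\label{sums}
A series $\bs f=\sum_{k\in\N_0}f_k\hbar^k$ with coefficients in a Banach space
is \emph{Gevrey} if $\|f_k\|\le C^{k+1}k!$. A series of sections is Gevrey on
$U$ if this holds for the supremum norm on a complex neighborhood of each point.
The Borel transform is $\B\bs f(\sigma)=\sum f_k\sigma^k/k!$. We say that
$\bs f$ \emph{continues along} an interval $I\ni0$ if $\B\bs f$ extends
holomorphically to a neighborhood of $I$. For $s\in I$ we then set
\[
 \Sigma_s\bs f=\frac1\hbar\int_0^se^{-\sigma/\hbar}\,\B\bs f(\sigma)\,\dd\sigma .
\]
Fix $\rho\in C_c^\infty((0,1))$ with $\rho\ge0$, $\int\rho=1$ and
$|\rho^{(k)}|\le C_a^{k+1}k!^{a}$ for every $a>1$. If $\bs f$ continues along
$[0,\infty)$, its \emph{averaged Borel sum} is
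\[
 \Sigma\bs f=\lim_{m\to\infty}\int\rho^{*m}(s)\,\Sigma_s\bs f\,\dd s,
\]
provided the limit exists. A Laurent series in $\hbar^{1/2}$ is written as
$\hbar^{-N}(\bs f'+\hbar^{1/2}\bs f'')$, and all these notions are applied to the
power series $\bs f'$ and $\bs f''$.
\end{definition}

The probability densities $\rho^{*m}$ escape to infinity. Hence $\Sigma\bs f$
equals the ordinary Borel sum $\lim_{s\to\infty}\Sigma_s\bs f$ whenever the
latter exists.

\begin{theorem}\label{main}
In Setup \ref{setup}, let $(U,\phi)$ be admissible and let $E_0$ be a level of
multiplicity $m_0$. There are Gevrey series
$\bs E_j\in E_0+\hbar^{1/2}\R[[\hbar^{1/2}]]$ and Gevrey Laurent series
$\bs a_j$ in $\hbar^{1/2}$ on $U$, $j=1,\dots,m_0$, with the following
properties. Here $\hbar E_j(\hbar)$ are the eigenvalues of $H_\hbar$ with
$E_j(\hbar)\to E_0$, suitably numbered, and $\psi_j(\hbar)$ is a suitable
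orthonormal basis of their spectral subspace.
\begin{enumerate}
\item As formal series,
$e^{\phi/\hbar}H_\hbar e^{-\phi/\hbar}\bs a_j=\hbar\bs E_j\bs a_j$, and the
Laplace expansion at $p$ of
$\hbar^{-n/2}\int\gamma[\bs a_i,\bs a_j]e^{-2\phi/\hbar}$ is $\delta_{ij}$.

\item $\bs E_j$ continues along $[0,S_0)$. For $0<s<S_0$ and $\varepsilon>0$,
\[
 E_j(\hbar)=\Sigma_s\bs E_j+O(e^{-(s-\varepsilon)/\hbar}),\qquad
 \|(H_\hbar-\hbar E_j(\hbar))\psi_j\|=O(e^{-s/\hbar}).
\]
If $\bs E_j$ differs from the other $\bs E_i$, then $\psi_j$ is an exact
eigenfunction.

\item If $x_0\in U$ and $0<s<S(x_0)$, then on a neighborhood of $x_0$ the series
$\bs a_j$ continues along $[0,s]$ and, for $\varepsilon>0$,
\[
 \hbar^{n/4}e^{\phi/\hbar}\psi_j=\Sigma_s\bs a_j+O(e^{-(s-\varepsilon)/\hbar})
\]
uniformly, together with all derivatives in $x$.

\item If $S_0=\infty$, all $\psi_j$ are exact eigenfunctions, and there is
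$\hbar_0>0$ such that for $0<\hbar<\hbar_0$
\[
 E_j(\hbar)=\Sigma\bs E_j,\qquad
 \hbar^{n/4}e^{\phi/\hbar}\psi_j=\Sigma\bs a_j .
\]
The second identity holds, with all derivatives, at every point with
$S(x)=\infty$, and in particular at $p$.
\end{enumerate}
\end{theorem}

The existence of series with Property 1 is the main assertion of
\cite[Thm.\ 2.7]{LR}. We construct them anew, because the other properties
require a particular choice of $\bs a_j$. In Property 4, the Taylor series at
$p$ determines the analytic section $\psi_j$ on all of $M$.

\begin{corollary}
In Setup \ref{setup}, let $M=\R^n$ with the Euclidean metric and $p=0$. Assume
that $n=1$, or that $2V+x\cdot\nabla V>0$ for $x\ne0$. Then every low lying
eigenvalue is, for small $\hbar$, the averaged Borel sum of its asymptotic
series. In particular, eigenvalues which agree up to $O(\hbar^\infty)$ are equal.
\end{corollary}

\begin{proof}
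Clearly $r_*=\infty$. On an outgoing trajectory $|\xi|^2=V>0$, so for $n=1$ it
never turns back. In general
$\frac{\dd}{\dd t}(x\cdot\xi)=2V+x\cdot\nabla V$, whereas $x\cdot\xi$ tends to
$0$ at both ends of an instanton. Thus $S_0=\infty$.
\end{proof}

\begin{remark}[Several wells]
Suppose that $V$ has other zeros. Theorem \ref{main} applies to every Agmon ball
$\{d<r\}$ whose closure is compact and contains none of them. Hence $\bs E_j$
continues along $[0,\min\{\inst,2r\})$. For an analytic multiple well on a
compact manifold, $r$ can approach the distance from $p$ to the nearest other
well.
\end{remark}

\begin{remark}[Sharpness]\label{sharp}
Take $\phi=x^2/2-x^3/3$, $V=\phi'^2$, $W=-\phi''$ on $M=(-\infty,b)$, $0<b<1$.
Then $S_0=2r_*=2\phi(b)$, which tends to $1/3$ as $b\to1$. For the lowest level,
$\bs a$ is constant in $x$ and
\[
 |\bs a|^{-2}=\sum\nolimits_k\frac{(2/3)^{2k}}{(2k)!}\,\Gamma(3k+\tfrac12)\,\hbar^k .
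\]
The Borel transform of this series has positive coefficients and radius of
convergence $1/3$, so it is singular at $1/3$. By Lemma \ref{inversion} below,
$\bs a$ cannot continue beyond $1/3$.

Next take $V=1-\cos x$ on the circle, where $S_0=\inst$. The periodic and the
antiperiodic problem have the same formal series, but their lowest eigenvalues
differ by $e^{-(S_0+o(1))/\hbar}$, see \cite{Ha}. So the series alone cannot give
a better exponential rate than Property 2.
\end{remark}

\begin{remark}
We do not claim that $S_0$ is a singularity in every example. Nor do we prove an
exponential bound for the Borel transforms when $S_0=\infty$, which is why
Property 4 uses the averaged sum. If the ordinary Borel integral converges, it
gives the true value.
\end{remark}

Section \ref{S3} turns estimates near the imaginary $\lambda$-axis into
statements about Borel transforms. Section \ref{S4} bounds the resolvent for
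complex $\hbar$. Section \ref{S5} constructs a formal and an exact basis for the
level $E_0$, and Section \ref{S6} compares the two. Theorem \ref{main} is proved
in Section \ref{S7}.

\section{Notation and first Constructions}\label{S3}

We write $\lambda=1/\hbar=\mu+i\nu$ and allow complex values. For a number
$0<\kappa<1$, to be fixed in Proposition \ref{resolvent}, put
\[
 D=\{\lambda\colon|\lambda|\ge R,\ \mu\ge|\lambda|^\kappa\},\qquad
 D_\eta=\{\lambda\in D\colon\mu\le\eta|\lambda|\},\qquad
 D_\eta^\pm=D_\eta\cap\{\pm\nu>0\}.
\]
The radius $R$ will be increased finitely many times. We use constantly that
$|\lambda|^N=O(e^{\delta\mu})$ on $D$ for all $N,\delta>0$, and that
$e^{-c|\lambda|}\le e^{-s\mu}$ on $D_\eta$ if $\eta\le c/s$.

We write $f\equiv g$ if $f-g=O(e^{-c|\lambda|})$ for some $c>0$. For a Gevrey
power series let $\tr f=\sum_{k\le c|\lambda|}f_k\lambda^{-k}$ with $c$ small.
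The following facts are standard, see \cite[Ch.\ 1]{Sj} and \cite[Ch.\ 5]{MiS}.
Up to $\equiv$, the sum $\tr f$ does not depend on $c$. Products of Gevrey series
are Gevrey and $\langle\bs f\bs g\rangle\equiv\tr f\tr g$. If $\bs f$ has values
in $\C^k$ and $F$ is holomorphic near $f_0$, then $F(\bs f)$ is Gevrey and
$\langle F(\bs f)\rangle\equiv F(\tr f)$. Finally, for small $\tau>0$,
\begin{equation}\label{gpm}
 \lambda^{-1}\tr f\equiv g_\pm(\lambda):=\int_0^{\mp i\tau}e^{-\lambda\sigma}
 \B\bs f(\sigma)\,\dd\sigma\qquad\text{on }D^\pm_{1/2}.
\end{equation}

\begin{definition}
Let $0<S\le\infty$. A Banach space valued function $f$ belongs to $\A_S$ if it
is holomorphic near $D$ for some $R$, satisfies $\|f\|\le Ce^{C|\lambda|}$ on
$D$, and there is a Gevrey power series $\bs f$ with this property: for every
$s<S$ there is $\eta>0$ such that $f-\tr f=O(e^{-s\mu})$ on $D_\eta$.
\end{definition}

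\begin{lemma}[Borel inversion]\label{inversion}
Let $f\in\A_S$ have the series $\bs f$.
\begin{enumerate}
\item[(a)] $\bs f$ continues along $[0,S)$, and
$f-\Sigma_s\bs f=O(|\lambda|e^{-s\mu})$ on $D$ for $0<s<S$. Conversely, if a
Gevrey series $\bs g$ continues along $[0,s]$, then $\Sigma_s\bs g\in\A_s$, with
series $\bs g$.
\item[(b)] $\A_S$ is closed under products, under substitution into holomorphic
functions, and under division by $\hbar$ when the constant term vanishes. The
series transform accordingly.
\item[(c)] If $S=\infty$, then $f(\lambda)=\Sigma\bs f$ for all real
$\lambda\ge\lambda_1$, where $\lambda_1$ depends only on $D$ and $\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The function $f$ is bounded on some $D_\eta$. The rest of $D$ lies in a
sector of opening less than $\pi$, so $f$ is bounded on $D$ by the
Phragm\'en--Lindel\"of principle.

Write $B=\B\bs f$ and fix $s<s'<S$. By \eqref{gpm} we have
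$f/\lambda-g_\pm=O(e^{-s'\mu})$ on $D_\eta^\pm$ for small $\eta$. Choose
$\vartheta<\pi/2$ with $\cos\vartheta<\eta$, and $\lambda_0>0$ so large that the
rays $\Gamma_\pm=\lambda_0+e^{\pm i\vartheta}\R_+$ lie in $D$. Then
\[
 I(\sigma)=\int_{\Gamma_+}e^{\lambda\sigma}\Bigl(\frac f\lambda-g_+\Bigr)\dd\lambda
 -\int_{\Gamma_-}e^{\lambda\sigma}\Bigl(\frac f\lambda-g_-\Bigr)\dd\lambda
\]
is holomorphic in the wedge $|\Im\sigma|<(s'-\Re\sigma)\cot\vartheta$. For
$-\tau<\sigma<0$ we can rotate both rays to the real axis. The terms with $f$
cancel, and
\[
 I(\sigma)=\int_{\lambda_0}^\infty e^{\lambda\sigma}(g_--g_+)\,\dd\lambda
 =\int_{-i\tau}^{i\tau}\frac{e^{\lambda_0(\sigma-\zeta)}}{\zeta-\sigma}B(\zeta)\,\dd\zeta .
\]
Let $I_1(\sigma)$ be the integral of the last integrand over the semicircle from
$i\tau$ through $-\tau$ to $-i\tau$. It is holomorphic off this semicircle, and
Cauchy's formula gives $2\pi iB=I+I_1$ on $(-\tau,0)$. Therefore $B$ continues
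along $[0,s')$.

Now decrease $\tau$ so that $B$ is holomorphic near $[0,s]+i[-\tau,\tau]$.
Integration along the sides of this rectangle gives
\[
 \lambda^{-1}\Sigma_s\bs f-g_\pm=O(e^{-\tau|\nu|})+O(e^{-s\mu})\qquad\text{on }D_{1/2}^\pm .
\]
The same computation proves the converse in (a). It also shows that
$e^{s\lambda}(f-\Sigma_s\bs f)/\lambda$ is bounded on some $D_\eta$, hence on $D$
by the Phragm\'en--Lindel\"of principle.

(b) By (a) and integration by parts, $\bs f$ is the asymptotic expansion of $f$
in $D$. In particular $f\to f_0$. The claims now follow from the rules for
$\tr f$.

(c) Let $\hat\rho(w)=\int e^{-w\sigma}\rho(\sigma)\,\dd\sigma$ and
$\kappa<\kappa'<1$. Integration by parts and the bounds on $\rho^{(k)}$ give
\[
 |\hat\rho(w)|\le C\exp\bigl((-\Re w)_+-|w|^{\kappa'}\bigr).
\]
For real $\lambda>0$ and $\zeta\in\partial D$ we have
$\Re\zeta\le C+2|\lambda-\zeta|^\kappa$. So
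$q=\sup_{\zeta\in\partial D}|\hat\rho(\lambda-\zeta)|<1$ for
$\lambda\ge\lambda_1$. The function
$\chi_m(\sigma)=\int_\sigma^\infty\rho^{*m}$ vanishes for $\sigma\ge m$ and has
the Laplace transform $F_m(w)=(1-\hat\rho(w)^m)/w$. Take $s>m$ and
$g_s(\zeta)=\int_0^se^{-\zeta\sigma}B(\sigma)\,\dd\sigma$. By Parseval's formula,
\[
 \frac1\lambda\int\rho^{*m}(t)\,\Sigma_t\bs f\,\dd t
 =\int_0^\infty\chi_me^{-\lambda\sigma}B\,\dd\sigma
 =\frac1{2\pi i}\int_{i\R}F_m(\lambda-\zeta)g_s(\zeta)\,\dd\zeta .
\]
Between $i\R$ and $\partial D$ the integrand is $O(|\zeta|^{-2})$, so we may
integrate over $\partial D$, oriented upwards. There we may replace $g_s$ by
$f/\zeta$. Indeed, by (a) the difference of the integrands is holomorphic and
$O(e^{-(s-m)\Re\zeta})$ in $D$, so its integral vanishes. Cauchy's formula now
shows that the right hand side equals $f(\lambda)/\lambda+O(q^m)$.
\end{proof}

\section{Rescaling for complex $\hbar$}\label{S4}

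For large $\mu$, the operator
\[
 P=P(\lambda)=\lambda^{-1}L+W+\lambda V
\]
is defined by its closed sectorial form $q_\lambda$ on the completion of
$\Gamma_c^\infty(M,\Eh)$ in the norm $\|\nabla u\|+\|(1+V)^{1/2}u\|$. This is a
holomorphic family of type (B), see \cite[Ch.\ VII]{Ka}. It satisfies
$P(\lambda)^*=P(\bar\lambda)$, and $P(1/\hbar)=H_\hbar/\hbar$ for real $\hbar$.
Let $\Gamma$ be a circle centered at $E_0$ whose closed disc contains no other
level. In this section
\[
 \lambda=e^{i\vartheta}/h,\qquad h>0,\qquad \epsilon=\cos\vartheta=\mu/|\lambda| .
\]
We first consider
$P_0=-\lambda^{-1}\sum\partial_j^2+W(p)+\lambda\sum\omega_j^2x_j^2$ on
$L^2(\R^n,\Eh_p)$.

\begin{lemma}\label{osc}
There is $N$ such that $\|(P_0-z)^{-1}\|\le C\epsilon^{-N}$ for $z\in\Gamma$ and
$|\vartheta|<\pi/2$.
\end{lemma}

\begin{proof}
We diagonalize $W(p)$ and rescale $x=h^{1/2}y$. It remains to treat the accretive
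operator $\mathcal N=\sum(-e^{-i\vartheta}\partial_{y_j}^2+e^{i\vartheta}\omega_j^2y_j^2)$,
with $z$ in a compact set disjoint from the numbers
$e_\alpha=\sum(2\alpha_j+1)\omega_j$. Let $h_\alpha$ be the normalized Hermite
eigenfunctions for $\vartheta=0$. The functions $h_\alpha(e^{i\vartheta/2}y)$ are
eigenfunctions of $\mathcal N$ with eigenvalues $e_\alpha$. They span a dense
subspace, and their conjugates are eigenfunctions of $\mathcal N^*$. The
associated rank one projections $\pi_\alpha$ have norm
$\|h_\alpha(e^{i\vartheta/2}\cdot)\|^2$. The generating function of the Hermite
polynomials gives $|H_k(w)|\le k!\,t^{-k}e^{2t|w|+t^2}$ for $t>0$. Taking
$t^2=k\epsilon$ and integrating against the Gaussian, we obtain
\[
 \|\pi_\alpha\|\le(C/\epsilon)^{|\alpha|+n/2}.
\]
Hence $\sum e^{-t_0e_\alpha}\|\pi_\alpha\|\le C$ for
$t_0=C_1\log(C_1/\epsilon)$ with $C_1$ large. For $t\ge t_0$ we thus have
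$e^{-t\mathcal N}=\sum e^{-te_\alpha}\pi_\alpha$. Fix $E>1+\max|z|$ and put
$\pi'=1-\sum_{e_\alpha\le E}\pi_\alpha$. Using the series for $t\ge t_0$ and
$\|e^{-t\mathcal N}\|\le1$ for $t\le t_0$, we get
$\|e^{-t\mathcal N}\pi'\|\le C\epsilon^{-N}e^{-tE}$ for all $t\ge0$ and some $N$.
The claim follows from
\[
 (\mathcal N-z)^{-1}=\sum_{e_\alpha\le E}\frac{\pi_\alpha}{e_\alpha-z}
 +\int_0^\infty e^{tz}e^{-t\mathcal N}\pi'\,\dd t .\qedhere
\]
\end{proof}

\begin{proposition}[The resolvent]\label{resolvent}
There are $\kappa<1$, $R$ and $N$ such that $\|(P-z)^{-1}\|\le|\lambda|^N$ for
$\lambda\in D$ and $z\in\Gamma$. The projection
$\Pi(\lambda)=\frac1{2\pi i}\oint_\Gamma(z-P)^{-1}\dd z$ is holomorphic in
$\lambda$ and has rank $m_0$.
\end{proposition}

\begin{proof}
We localize at the scale $h^{2/5}$, as in \cite{Si}. Let
$\|u\|_+^2=h\|\nabla u\|^2+h^{-1}\|V^{1/2}u\|^2+\|u\|^2$, and let $\|\cdot\|_-$
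be the dual norm. For large $\mu$ we have
$\Re q_\lambda(u,u)\ge\frac\epsilon2\|u\|_+^2-C\|u\|^2$. So $(P-z)u=f$ implies
\begin{equation}\label{coercive}
 \|u\|_+\le C\epsilon^{-1}(\|u\|+\|f\|).
\end{equation}
The same holds for $P_0$ and $P_0^*$. By Lemma \ref{osc} and duality,
$(P_0-z)^{-1}$ therefore has norm $O(\epsilon^{-N_1})$ from $\|\cdot\|_-$ to
$L^2$, for some $N_1$.

Use a unitary frame near $p$, and let $\chi_h=\chi(h^{-2/5}x)$, where
$\chi\in C_c^\infty(\R^n)$ equals $1$ near $0$. Since $V\ge ch^{4/5}$ on
$\supp(1-\chi_h)$,
\[
 \|(1-\chi_h)u\|\le Ch^{1/10}\|u\|_+ .
\]
Next compare the forms of $P$ and $P_0$ on $\supp\chi_h$. The metric, the volume
density, $V$ and $W$ contribute relative errors $O(h^{2/5})$. The connection and
$K$ contribute $O(h^{1/2})$, and $\dd\chi_h$ contributes $O(h^{1/2-2/5})$. Thus
$\|(P_0-z)\chi_hu-\chi_hf\|_-\le Ch^{1/10}\|u\|_+$, and
\begin{equation}\label{local}
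 \|\chi_hu-(P_0-z)^{-1}\chi_hf\|\le C\epsilon^{-N_1}h^{1/10}\|u\|_+ .
\end{equation}
On $D$ we have $\epsilon\ge h^{1-\kappa}$. Choose $\kappa$ with
$(1-\kappa)(N_1+1)<1/10$. For large $R$, the last three displayed estimates give
$\|u\|\le C\epsilon^{-N_1}\|f\|$. The adjoint satisfies the same bound, so $P-z$
is invertible.

For real $\lambda\to\infty$, integrating these estimates over $\Gamma$ gives
$(1-\chi_h)\Pi=o(1)$ and $\chi_h\Pi=\Pi_0\chi_h+o(1)$. Here $\Pi_0$ is the
spectral projection of $P_0$. It is orthogonal, has rank $m_0$, and satisfies
$\Pi_0(1-\chi_h)=o(1)$. Hence $\Pi$ has rank $m_0$ for large real $\lambda$, and
by continuity on $D$.
\end{proof}

The next estimate is of Agmon type. A one-dimensional version for fixed
$\arg\lambda$ appears in \cite{AFHR}.

\begin{proposition}\label{agmon}
Let $\delta>0$. Uniformly for $\lambda\in D$, $z\in\Gamma$ and closed subsets
$B,B'$ of a fixed compact set,
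\[
 \|1_B(P-z)^{-1}1_{B'}\|\le Ce^{-(d(B,B')-\delta)\mu}.
\]
\end{proposition}

\begin{proof}
Let $\delta_1>0$ be small and $\beta=(1-\delta_1)\min\{d(\cdot,B'),d(B,B')\}$.
Then $V-|\dd\beta|^2\ge\delta_1V$ almost everywhere. With
$a=\|\nabla u\|$ and $b=\||\dd\beta|u\|$ we have
\[
 \Re\lambda^{-1}\bigl(\nabla e^{\mu\beta}u,\nabla e^{-\mu\beta}u\bigr)
 \ge\frac\mu{|\lambda|^2}\bigl(a^2-2|\nu|ab-\mu^2b^2\bigr)\ge-\mu b^2 .
\]
Consequently
\[
 \Re q_\lambda(e^{\mu\beta}u,e^{-\mu\beta}u)\ge\int\bigl(\mu\delta_1V-C(1+V)\bigr)|u|^2 .
\]
Let $X=C_01_{\{d\le\delta_1\}}$ with $C_0$ a large constant. For large $\mu$ it
follows that $R_1=(P+X-z)^{-1}$ exists and
$\|e^{\mu\beta}R_1e^{-\mu\beta}\|\le1$. Now
\[
 (P-z)^{-1}=R_1+R_1XR_1+R_1X(P-z)^{-1}XR_1 ,
\]
and $\beta$ varies by at most $2\delta_1$ on $\supp X$. Proposition
\ref{resolvent} gives
$\|e^{\mu\beta}(P-z)^{-1}e^{-\mu\beta}\|\le C|\lambda|^Ne^{2\delta_1\mu}$, which
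proves the claim.
\end{proof}

Interior elliptic estimates for $L$ convert local $L^2$ bounds for solutions of
$(P-z)u=f$ into $C^k$ bounds. The loss is a power of $|\lambda|$ depending only
on $k$. We shall use this without further comment.

\section{The formal Eigenvalue Problem}\label{S5}

For a complex phase $\varphi(t,x)$, the product rule gives
\begin{equation}\label{conj}
 e^{\lambda\varphi}(\partial_t+P)e^{-\lambda\varphi}
 =\lambda\bigl(V-\partial_t\varphi-g(\dd\varphi,\dd\varphi)\bigr)
 +\partial_t+T_\varphi+\lambda^{-1}L,
\end{equation}
where $T_\varphi=2\nabla_{\grad\varphi}+\operatorname{div}\grad\varphi+W$ and $g$
is extended bilinearly. With $T=T_\phi$ we have
$e^{\lambda\phi}Pe^{-\lambda\phi}=T+\hbar L$ on $U$.

\begin{lemma}[Transport]\label{transport}
Let $x(t)$, $0\le t\le t_1$, be a curve in $M$. Let $\varphi(t,x)$ be smooth in
$t$ and holomorphic in $x$ near this curve, with $\dot x=2\grad\varphi$. Let $f$
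be a bounded holomorphic section on a fixed complex neighborhood of $x(0)$.
Define $b_k$ by
\[
 (\partial_t+T_\varphi)b_k=-Lb_{k-1},\qquad b_{-1}=0,\quad b_0|_{t=0}=f,\quad
 b_k|_{t=0}=0\ \ (k\ge1).
\]
Then $|b_k|\le C^{k+1}k!\sup|f|$ on a complex neighborhood of $x(t)$ which does
not depend on $k$ or $f$. This is uniform over compact families of curves and
phases.
\end{lemma}

\begin{proof}
Pull back by the holomorphic flow of $2\grad\varphi$, starting from a small
complex ball of radius $r$ around $x(0)$. Then change the frame by the
fundamental matrix of the resulting linear ordinary differential equation. The
system becomes $\partial_tb_k=-L_tb_{k-1}$, where $L_t$ is a second order
operator with bounded holomorphic coefficients. Thus
\[
 b_k(t)=(-1)^k\int_{0<\tau_1<\dots<\tau_k<t}L_{\tau_k}\cdots L_{\tau_1}f\,\dd\tau .
\]
Cauchy's inequalities on $k$ nested balls give
$|b_k|\le(Ck^2)^k\,t^k\sup|f|/k!$ on the ball of radius $r/2$.
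\end{proof}

We treat the whole level at once. A \emph{row} is an $m_0$-tuple of sections, on
which $m_0\times m_0$ matrices act from the right.

\begin{proposition}[The formal basis]\label{formal}
There are a linear map $\ell$ from sections near $p$ to $\C^{m_0}$, depending
only on a finite jet at $p$, a row $\bs u=\sum_{k\in\N_0}\hbar^ku_k$ which is
Gevrey on $U$, and a Gevrey matrix $\bs Z=\sum_{k\in\N_0}\hbar^kZ_k$ with
$\spec Z_0=\{E_0\}$, such that
\[
 (T+\hbar L)\bs u=\bs u\bs Z,\qquad\ell(\bs u)=1 .
\]
\end{proposition}

\begin{proof}
In analytic coordinates and an analytic frame at $p$, let
$\|f\|_r=\sum|f_\alpha|r^{|\alpha|}$ for $f=\sum f_\alpha x^\alpha$, and let
$\mathsf N=1+\sum x_j\partial_j$. Since
$\phi=\frac12\sum\omega_jx_j^2+O(|x|^3)$, the leading part of $T$ is
\[
 T_0=2\sum\omega_jx_j\partial_j+\sum\omega_j+W(p).
\]
It acts on $x^\alpha\Eh_p$ with the eigenvalues \eqref{levels}. For $z$ near
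$\Gamma$ and small $r$ we therefore have, with $C$ independent of $r$,
\[
 \|\mathsf N(T_0-z)^{-1}f\|_r\le C\|f\|_r,\qquad
 \|(T-T_0)f\|_r\le Cr\|\mathsf Nf\|_r .
\]
By a Neumann series, $R_0(z)=(T-z)^{-1}$ exists and
$\|\mathsf NR_0(z)f\|_r\le C\|f\|_r$ for $r\le r_0$.

Deforming $T$ linearly to $T_0$ shows that its Riesz projection $\pi$ for
$\Gamma$ has rank $m_0$. On functions vanishing to high order at $p$, the Neumann
series converges in the whole disc bounded by $\Gamma$. So $\pi$ annihilates
these functions. Choose a basis $u_0$ of the range of $\pi$ and define $\ell$ by
$\pi f=u_0\,\ell(f)$. Since $T-T_0$ raises the order of vanishing, the only
eigenvalue of $T$ inside $\Gamma$ is $E_0$.

For $r_0/2\le r'<r\le r_0$ we have $\|Lf\|_{r'}\le C\|\mathsf N^2f\|_{r'}$ and
$\|\mathsf Nf\|_{r'}\le C(r-r')^{-1}\|f\|_r$. Hence
$\|LR_0(z)f\|_{r'}\le C(r-r')^{-1}\|f\|_r$, and with $k$ equal steps
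\begin{equation}\label{gevrey}
 \|R_0(z)(LR_0(z))^kf\|_{r_0/2}\le C(Ck)^k\|f\|_{r_0}.
\end{equation}
The series $\bs R(z)=\sum_k(-\hbar)^kR_0(z)(LR_0(z))^k$ inverts $T+\hbar L-z$ on
power series with holomorphic germs as coefficients. By the resolvent identity,
$\bs\Pi=-\frac1{2\pi i}\oint_\Gamma\bs R(z)\,\dd z$ is a projection commuting with
$T+\hbar L$. It equals $\pi$ modulo $\hbar$. Subtracting leading terms
successively, one sees that $\bs\Pi u_0$ is a basis of its range over
$\C[[\hbar]]$. Put
\[
 \bs u=\bs\Pi u_0\cdot\ell(\bs\Pi u_0)^{-1},\qquad \bs Z=\ell\bigl((T+\hbar L)\bs u\bigr).
\]
These series satisfy the stated identities near $p$, and they are Gevrey there by
\eqref{gevrey}.

The equations for the $u_k$ are linear ordinary differential equations along the
flow $\Phi_t$. So the $u_k$ extend analytically to $U$. Finally,
$\bs b=\bs ue^{-t\bs Z}$ solves $(\partial_t+T+\hbar L)\bs b=0$ with initial value
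$\bs u$. Every $x\in U$ is joined by a flow line to a point close to $p$. Apply
Lemma \ref{transport} along this line, with $\varphi=\phi$ and $f=u_j$. Since
$j!\,k!\le(j+k)!$, the series $\bs ue^{-t\bs Z}$ is Gevrey near $x$, and so is
$\bs u$.
\end{proof}

Let $w$ be a row in $\Gamma_c^\infty(M,\Eh)$ and $Z'$ a matrix with spectrum inside
$\Gamma$. Multiplying $(z-P)w=w(z-Z')-(Pw-wZ')$ by both resolvents and
integrating gives
\begin{equation}\label{project}
 \Pi w-w=\frac1{2\pi i}\oint_\Gamma(z-P)^{-1}(Pw-wZ')(z-Z')^{-1}\dd z .
\end{equation}

\begin{proposition}[The exact basis]\label{exact}
For $\lambda\in D$, the range of $\Pi(\lambda)$ has a unique basis
$\Psi(\lambda)$ with $\ell(e^{\lambda\phi}\Psi)=1$. It is holomorphic in
$\lambda$ and polynomially bounded, in $L^2$ and locally in every $C^k$. So is the
matrix $Z(\lambda)$ defined by $P\Psi=\Psi Z$. For $\delta>0$ and $B$ in a fixed
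compact set,
\begin{equation}\label{decay}
 \|1_B\Psi\|\le Ce^{-(d(p,B)-\delta)\mu}.
\end{equation}
\end{proposition}

\begin{proof}
Let $w=\chi e^{-\lambda\phi}\sum_{k\le m}\lambda^{-k}u_k$ and
$Z'=\sum_{k\le m}\lambda^{-k}Z_k$, where $\chi\in C_c^\infty(U)$ equals $1$ near
$p$. Then $\ell(e^{\lambda\phi}w)=1$, and $Pw-wZ'=O(|\lambda|^{k-m})$ in $C^k$. For
large fixed $m$, \eqref{project} and Proposition \ref{resolvent} give
$\ell(e^{\lambda\phi}\Pi w)=1+o(1)$. Since $\Pi$ has rank $m_0$, we obtain
\[
 \Psi=\Pi w\cdot\ell(e^{\lambda\phi}\Pi w)^{-1},\qquad
 Z=\ell\bigl((T+\lambda^{-1}L)e^{\lambda\phi}\Psi\bigr).
\]
This proves all claims except \eqref{decay}. For that, take $\chi$ supported in
$\{d<\delta/2\}$ and apply Proposition \ref{agmon}.
\end{proof}

\section{Quasimodes beyond the Caustics}\label{S6}

Fix $x_0\in U$ and $0<s<S(x_0)$. We work with $\lambda\in D_{1/2}^+$. For
$D_{1/2}^-$ one replaces $i$ by $-i$ throughout. For sections, $\equiv$ refers to
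every $C^k$ norm.

Let $\mathcal C$ be the closure of the backward flow line through $x_0$. For large
$t$, the map $\Phi_{-t}$ sends a neighborhood of $\mathcal C$ into a chart at $p$.
Hence $\mathcal C$ has a neighborhood $\Omega\Subset U$ whose closure lies in one
analytic chart. Choose $\chi,\tilde\chi\in C_c^\infty(\Omega)$ with $\chi=1$ near
$\mathcal C$ and $\tilde\chi=1$ near $\supp\chi$. For $y\in Y=\supp\dd\chi$, let
$(x_y(t),\xi_y(t))$ be the outgoing trajectory passing through
$(y,\dd\phi(y))$ at $t=0$. Its action $J_y$ satisfies $J_y(0)=\phi(y)>0$.

\begin{lemma}[Stopping times]\label{stop}
There are $\delta>0$ and a measurable function $t_y\ge0$ on $Y$, with finitely
many values, such that the arcs $x_y([0,t_y])$ lie in a compact subset of
$M\setminus\{p,x_0\}$ and
\begin{equation}\label{far}
 J_y(t_y)+d(x_y(t_y),x_0)\ge s+\phi(x_0)+\delta,\qquad
 J_y(t_y)+d(x_y(t_y))\ge s+\delta .
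\end{equation}
\end{lemma}

\begin{proof}
Choose $s<s'<S(x_0)$ and put $F(t)=J_y(t)+d(x_y(t),x_0)$. Suppose that
$F(t)<s'+\phi(x_0)$ for all $t\ge0$ at which the trajectory exists. Since
$d(x_y(t))\le J_y(t)$,
\[
 2d(x_y(t))\le F(t)+d(x_0)\le s'+\phi(x_0)+d(x_0)<2r_* .
\]
So the trajectory stays in a compact set and exists for all time. The function
$V(x_y(t))$ is Lipschitz and integrable, hence tends to $0$. Thus the trajectory
is an instanton, and $J_y(\infty)\le s'+\phi(x_0)-d(x_0)<\inst$. This is
impossible.

Let $t_y$ be the first time $t\ge0$ with $F(t)\ge s'+\phi(x_0)$. Suppose that
$x_y(t)=x_0$ for some $t\le t_y$. Then $t>0$, so
$J_y(t)=F(t)\le s'+\phi(x_0)<S_2(x_0)$. Hence $\xi_y(t)=\dd\phi(x_0)$ and
$y\in\mathcal C$, which is false. The arc also avoids $p$, since the only point of
zero energy over $p$ is an equilibrium.

With $\delta=(s'-s)/2$, the same $t_y$ serves for a compact neighborhood of $y$ in
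$Y$, and finitely many of these cover $Y$. The second inequality in \eqref{far}
follows from the first, because $d(x_0)\le\phi(x_0)$.
\end{proof}

Below, $x^2$ denotes $\sum x_j^2$, also for complex $x$.

\begin{lemma}[Wave packets]\label{packets}
Let $f_y$ be rows which are holomorphic and bounded on a complex neighborhood of
$\overline\Omega$, uniformly in $y\in Y$ and $\lambda$, and continuous in $y$. For
small $\delta'>0$ there are smooth rows $w_y(t)$, $0\le t\le t_y$, supported in
$\{x\colon d(x,x_y(t))\le\delta'\}$, such that uniformly in $t$ and $y$
\[
 (\partial_t+P)w_y\equiv0,\qquad
 w_y(0)\equiv\tilde\chi\,e^{-\lambda\phi+i\lambda(x-y)^2}f_y,\qquad
 \|w_y(t)\|\le Ce^{-(J_y(t)-\delta')\mu}.
\]
\end{lemma}

\begin{proof}
We solve
\[
 \partial_t\varphi+g(\dd\varphi,\dd\varphi)=V,\qquad\varphi(0,x)=\phi(x)-i(x-y)^2
\]
by holomorphic characteristics near the real trajectory $(x_y,\xi_y)$. The
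Hermitian form $\Im(\overline{\dot x}\cdot\dot\xi)$ on complex tangent vectors
$(\dot x,\dot\xi)$ is preserved by real symplectic maps. It is negative definite on
the tangent space of the graph of $\dd\varphi(0,\cdot)$ at $y$. It therefore
remains negative definite on the image of this space under the linearized flow.
So that image is always the graph of a symmetric matrix with negative definite
imaginary part. This is the usual Gaussian beam argument \cite{Ra}.

By compactness, $\varphi(t,\cdot)$ exists on a complex neighborhood of $x_y(t)$ of
uniform size. At $x_y(t)$ we have $\varphi=J_y(t)$ and $\dd\varphi=\xi_y(t)$, both
real. In a thin real tube around the curve it follows that
\[
 \Re\varphi\ge J_y(t)-\delta'\ge0,\qquad\Im\varphi\le-c\,\operatorname{dist}_g(x,x_y(t))^2 .
\]
Let $\theta(t,x)$ be a cutoff supported in this tube and equal to $1$ in a thinner
one. With $b_k$ from Lemma \ref{transport} for $f=f_y$, put
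\[
 w_y=\theta\,e^{-\lambda\varphi}\sum\nolimits_{k\le m}\lambda^{-k}b_k,\qquad
 m=\lfloor c_1|\lambda|\rfloor ,
\]
where $c_1>0$ is small. The sum is bounded, and
$|e^{-\lambda\varphi}|=e^{-\mu\Re\varphi+\nu\Im\varphi}$ with $\nu\ge|\lambda|/2$.
This gives the norm bound, and it shows that all errors due to the cutoff are
$\equiv0$. By \eqref{conj}, the only other term in $(\partial_t+P)w_y$ is
$\theta e^{-\lambda\varphi}\lambda^{-m-1}Lb_m\equiv0$.
\end{proof}

We now cut off the WKB solution in such a way that the error is a superposition of
wave packets. With $c_\lambda=(-i\lambda/\pi)^{n/2}$, let
\[
 \chi_\lambda(x)=c_\lambda\int_{\R^n}e^{i\lambda(x-y)^2}\chi(y)\,\dd y,\qquad
 v=\tilde\chi\,\chi_\lambda\,e^{-\lambda\phi}\tr u .
\]
The Gaussian kernel has integral $1$. So $\chi_\lambda$ is bounded on $\R^n$,
$\chi_\lambda\equiv1$ near $\mathcal C$, and $\chi_\lambda\equiv0$ on
$\supp\dd\tilde\chi$. Proposition \ref{formal} gives
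\[
 Pv-v\tr Z\equiv\tilde\chi\,e^{-\lambda\phi}\,[T+\lambda^{-1}L,\chi_\lambda]\tr u
 =\tilde\chi\,e^{-\lambda\phi}\sum_{1\le|\alpha|\le2}(\partial^\alpha\chi_\lambda)f_\alpha ,
\]
where the $f_\alpha$ are holomorphic and uniformly bounded near $\overline\Omega$.
Since $\partial^\alpha\chi_\lambda=(\partial^\alpha\chi)_\lambda$, Lemma
\ref{packets} with $f_y=\sum_\alpha\partial^\alpha\chi(y)f_\alpha$ yields
$Pv-v\tr Z\equiv c_\lambda\int_Yw_y(0)\,\dd y$. We define
\begin{equation}\label{quasimode}
 w=v-c_\lambda\int_Y\int_0^{t_y}w_y(t)\,e^{t\tr Z}\,\dd t\,\dd y .
\end{equation}
The row $\tilde w=w_ye^{t\tr Z}$ satisfies
$P\tilde w-\tilde w\tr Z\equiv-\partial_t\tilde w$. Therefore
\begin{equation}\label{residual}
 Pw-w\tr Z\equiv c_\lambda\int_Yw_y(t_y)\,e^{t_y\tr Z}\,\dd y .
\end{equation}
We take $\delta'\le\delta/10$, and so small that all packets vanish on fixed
neighborhoods of $p$ and $x_0$.

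\begin{proposition}\label{compare}
There are $\eta>0$ and a neighborhood $U'\Subset U$ of $x_0$ such that, for every
$k$,
\begin{equation}\label{match}
 e^{\lambda\phi}\Psi=\tr u+O(e^{-s\mu})\quad\text{in }C^k(\overline{U'}),
 \qquad\lambda\in D_\eta .
\end{equation}
Thus $e^{\lambda\phi}\Psi|_{U'}\in\A_s$, with series $\bs u$. Moreover
$Z\in\A_{S_0}$, with series $\bs Z$.
\end{proposition}

\begin{proof}
Insert \eqref{residual} into \eqref{project}, with $Z'=\tr Z$. By Lemma
\ref{packets}, Proposition \ref{agmon} and \eqref{far}, in every $C^k$ norm
\[
 \Pi w-w=O(e^{-c|\lambda|})+
 \begin{cases}
  O(e^{-(s+\phi(x_0)+\delta/2)\mu})&\text{near }x_0,\\
  O(e^{-(s+\delta/2)\mu})&\text{near }p.
 \end{cases}
\]
Near both points, $w\equiv e^{-\lambda\phi}\tr u$. All of this holds on
$D_{1/2}^+$, so $c$ is fixed before $\eta$ is chosen. On $D_\eta^+$ with $\eta$
small, the terms $O(e^{-c|\lambda|})$ are absorbed by the others. We obtain
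$\ell(e^{\lambda\phi}\Pi w)=1+O(e^{-s\mu})$. Since
$\Pi w=\Psi\,\ell(e^{\lambda\phi}\Pi w)$, this means
\begin{equation}\label{normal}
 \Psi=\Pi w\cdot(1+O(e^{-s\mu})).
\end{equation}
Now \eqref{match} follows on any small $U'$ with $\phi\le\phi(x_0)+\delta/4$. For
the last claim take $x_0=p$ and use
$Z=\ell((T+\lambda^{-1}L)e^{\lambda\phi}\Psi)$.
\end{proof}

It remains to control the normalization. The Gram matrix
$G(\lambda)=\lambda^{n/2}\bigl(\Psi(\bar\lambda),\Psi(\lambda)\bigr)$ is
holomorphic and polynomially bounded on $D$.

\begin{proposition}\label{gram}
$G\in\A_{S_0}$. Its series $\bs G$ is the Laplace expansion at $p$ of
$\hbar^{-n/2}\int\gamma[\bs u,\bs u]e^{-2\phi/\hbar}$.
\end{proposition}

\begin{proof}
Let $s<S_0$, and let $U'$ be given by Proposition \ref{compare} for $x_0=p$. By the
analytic Morse lemma there are coordinates with $2\phi=x^2$. Repeat the
construction of $w$ in these coordinates, with a small ball
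$\Omega=\{|x|<r\}\subset U'$ and $\supp\chi\subset\{|x|<r/2\}$. In this proof,
$f\approx g$ means that $f-g=O(|\lambda|^Ne^{-s\mu})$ on $D_\eta^+$ for some $N$ and
$\eta$. Since $\Pi(\lambda)^*=\Pi(\bar\lambda)$, \eqref{normal} gives
$G\approx\lambda^{n/2}(\Psi(\bar\lambda),w)$.

The wave packets do not contribute to this product. Indeed, the matrix
$\zeta_y(t)=(\Psi(\bar\lambda),w_y(t))$ satisfies
$\partial_t\zeta_y\equiv-Z(\bar\lambda)^*\zeta_y$, and $Z$ is bounded by
Proposition \ref{compare} and Lemma \ref{inversion}. Moreover
$\zeta_y(t_y)=O(e^{-s\mu})$ by \eqref{decay}, \eqref{far} and Lemma \ref{packets}.
Solving the differential equation backwards gives $\zeta_y(t)\approx0$ for
$0\le t\le t_y$. Using \eqref{quasimode}, and \eqref{match} at $\bar\lambda$, we get
\[
 G\approx\lambda^{n/2}(\Psi(\bar\lambda),v)\approx
 \lambda^{n/2}\int_{|x|\le r}\chi_\lambda(x)\,e^{-\lambda x^2}\tr k(x)\,\dd x .
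\]
Here $\bs k=\gamma[\bs u,\bs u]\det(g_{ij})^{1/2}$ extends to a Gevrey series on the
complex ball of radius $2r$, if $r$ is small.

The function $\chi_\lambda$ is entire. For $x=a+ib$ and $\mu\le\nu$,
\begin{equation}\label{gauss}
 \Re\bigl(i\lambda(x-y)^2\bigr)\le-\tfrac\nu2|a-y|^2+3\nu|b|^2 .
\end{equation}
By Stokes' theorem we rotate the ball by $e^{-i\theta}$, with $\theta>0$ small and
fixed. On the collar swept out by its boundary, $|e^{-\lambda x^2}|\le1$ and
$\chi_\lambda\equiv0$ by \eqref{gauss}. On the rotated ball,
$|e^{-\lambda x^2}|\le e^{-\nu|x|^2\sin2\theta}$. There \eqref{gauss} gives
$|1-\chi_\lambda|\le Ce^{3\nu|x|^2\sin^2\theta}$, with an additional factor
$e^{-c\nu}$ near $0$. Hence $\chi_\lambda$ may be replaced by $1$, up to $\equiv$.

What remains is a Gaussian integral with a holomorphic Gevrey amplitude. Its
large parameter $\lambda e^{-2i\theta}$ lies in a closed subsector of the right half
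plane. The analytic Laplace method \cite[Ch.\ 2]{Sj}, that is, Taylor expansion of
the amplitude to order $c|\lambda|$, shows that it is $\equiv\tr G$, where
\[
 \bs G=\pi^{n/2}\sum\nolimits_m\frac{\hbar^m}{4^mm!}
 \Bigl(\sum\nolimits_j\partial_j^2\Bigr)^m\bs k\,\Big|_{x=0}
\]
is Gevrey. The same holds on $D_\eta^-$, and $s<S_0$ was arbitrary.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{S7}

Let $\A$ be the ring of scalar functions in $\A_{S_0}$, and let
$\mathcal R=\A+\hbar^{1/2}\A$. Each element of $\mathcal R$ has an asymptotic series
in $\hbar^{1/2}$. By Lemma \ref{inversion}(b), an element with zero constant term is
divisible by $\hbar^{1/2}$ in $\mathcal R$. The ring $\mathcal R$ is also closed under
holomorphic substitution: split $F(f'+tf'')$ into its even and odd parts in
$t=\hbar^{1/2}$, and apply the same lemma.

Call an element \emph{flat} if its series vanishes. By Lemma \ref{inversion}(a) and
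(c), a flat element is $O(e^{-s\mu})$ for all $s<S_0$, and it is zero if
$S_0=\infty$. For matrices put $A^\sharp(\lambda)=A(\bar\lambda)^*$. This operation
preserves $\A$ and $\mathcal R$.

\medskip\noindent\emph{Step 1: Orthonormalization.}
Let $\lambda$ be real and $\xi\in\C^{m_0}$. We have
$\xi=\ell(e^{\lambda\phi}\Psi\xi)$, and $\|P^k\Psi\xi\|\le C_k\|\Psi\xi\|$ by the
spectral theorem. Elliptic estimates give $|\xi|\le\lambda^N\|\Psi\xi\|$. Hence
$G\ge\hbar^{N'}$ for small real $\hbar$ and some $N'$.

Apply the Gram--Schmidt process for the form $G$ to the standard basis of
$\C^{m_0}$, postponing normalization. Inductively, each squared length lies in
$\A[\hbar^{-1}]$ and is at least $\hbar^{N'}$. It thus has the form
$c\,\hbar^k(1+O(\hbar))$ with $c>0$ and $k\in\mathbb Z$. So it is invertible in
$\A[\hbar^{-1}]$, and it has an invertible square root in $\mathcal R[\hbar^{-1}]$.
We obtain a matrix $\Lambda$ over $\mathcal R[\hbar^{-1}]$ with
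$\Lambda^\sharp G\Lambda=1$.

For real $\hbar$, the row $\hbar^{-n/4}\Psi\Lambda$ is an orthonormal basis of the
range of $\Pi$. In this basis $P$ has the matrix
\[
 A=\Lambda^{-1}Z\Lambda=\Lambda^\sharp GZ\Lambda .
\]
Therefore $A^\sharp=A$. The eigenvalues of $A$ are those of $Z$, so they tend to
$E_0$. Consequently $A$ has entries in $\mathcal R$ and constant term $E_0\cdot1$.

\medskip\noindent\emph{Step 2: Diagonalization.}
We claim that for any square matrix $A=A^\sharp$ over $\mathcal R$ there is a matrix
$Q$ over $\mathcal R$, with $Q^\sharp Q=1$, such that $Q^\sharp AQ$ is block diagonal
with the following two properties. Each block is a scalar plus a flat matrix, and
different blocks have different scalar series.

We use induction on the size. Let $a$ be the normalized trace of $A$. If $A-a$ is
flat, we are done. Otherwise $A=a+\hbar^kA'$ with $k\in\N_0/2$, where $A'$ is a
matrix over $\mathcal R$ whose constant term $A_0'$ is Hermitian, traceless and
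nonzero. After a constant unitary change of basis, $A_0'$ is diagonal. It has at
least two distinct eigenvalues; let $\pi_i^0$ be its eigenprojections. The
corresponding Riesz projections $\pi_i$ of $A'$ are holomorphic functions of the
entries of $A'$, so they have entries in $\mathcal R$. Put
\[
 X=\sum\nolimits_i\pi_i\pi_i^0,\qquad Q_1=X(X^\sharp X)^{-1/2}.
\]
Then $X$ has constant term $1$, $\pi_iX=X\pi_i^0$, and $X^\sharp X$ commutes with every
$\pi_i^0$. So $Q_1$ has entries in $\mathcal R$, $Q_1^\sharp Q_1=1$ and
$\pi_iQ_1=Q_1\pi_i^0$. Thus $Q_1^\sharp AQ_1$ splits into smaller blocks, whose
eigenvalues differ at order $\hbar^k$. The induction hypothesis applies to each
block.

\medskip\noindent\emph{Step 3: Conclusion.}
With $A$ from Step 1 and $Q$ from Step 2, define
\[
 (\psi_1,\dots,\psi_{m_0})=\hbar^{-n/4}\Psi\Lambda Q,\qquad
 (\bs a_1,\dots,\bs a_{m_0})=\bs u\,\bs\Lambda\,\bs Q ,
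\]
where $\bs\Lambda$ and $\bs Q$ are the series of $\Lambda$ and $Q$. Let
$e_j\in\mathcal R$ be the diagonal entries of $Q^\sharp AQ$, and $\bs E_j$ their
series. These are real and have constant term $E_0$. The $\psi_j$ are orthonormal,
and the $\bs a_j$ are Gevrey on $U$ by Proposition \ref{formal}.

Passing to series in $Z\Lambda Q=\Lambda Q\,(Q^\sharp AQ)$ and
$(\Lambda Q)^\sharp G\,\Lambda Q=1$ gives Property 1, by Propositions \ref{formal} and
\ref{gram}.

In the basis $\psi_j$, the operator $H_\hbar/\hbar$ is represented by
$\operatorname{diag}(e_j)$ plus a flat Hermitian matrix. By Weyl's inequality, its
eigenvalues can be numbered so that $E_j(\hbar)-e_j=O(e^{-s/\hbar})$ for all
$s<S_0$. If $\bs E_j$ differs from the other series, its block has size one, so
$\psi_j$ is an eigenfunction. Lemma \ref{inversion}(a), applied to the two components
of $e_j$, completes the proof of Property 2.

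For Property 3, apply Proposition \ref{compare} with some $s'\in(s,S(x_0))$. Since
$s'\le S_0$, Lemma \ref{inversion}(b) shows that near $x_0$
\[
 \hbar^{n/4}e^{\phi/\hbar}\psi_j=\hbar^{-N}(f'+\hbar^{1/2}f''),\qquad f',f''\in\A_{s'},
\]
with values in any $C^k$, and that this function has the series $\bs a_j$. Lemma
\ref{inversion}(a) gives the continuation and the estimate.

Finally let $S_0=\infty$. Flat elements vanish, so $Q^\sharp AQ$ is diagonal. Hence the
$\psi_j$ are eigenfunctions and $E_j(\hbar)=e_j$. At a point with $S(x)=\infty$, the
values and derivatives of $f'$ and $f''$ belong to $\A_\infty$. All these functions are
holomorphic on one domain $D$, namely a common domain of $\Psi$ and of the components
of $\Lambda$, $Q$ and $e_j$. Lemma \ref{inversion}(c) therefore gives Property 4 with a
single $\hbar_0$. \qed

\end{document}
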